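\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\P{\mathcal P}
\def\G{\mathcal G}
\def\FF{\mathbf F}
\def\CC{\mathbf C}
\def\MM{\mathbb M}
\def\e{\varepsilon}
\def\vphi{\varphi}
\def\pa{\partial}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cc}{\subset\subset}
\newcommand\res{\mathop{\hbox{\vrule height 7pt width .3pt depth 0pt \vrule height .3pt width 5pt depth 0pt}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
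\newtheorem{remark}[theorem]{Remark}

\title[The singular set in the anisotropic Plateau problem]{Uniform rectifiability and the size of the singular set in the anisotropic Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen the compactness principle of De Lellis, De Rosa and Ghiraldin \cite{DLDRG}. Under their hypotheses, the limit of a minimizing sequence is uniformly rectifiable. If the Lagrangian is elliptic and deformations are admitted then, in any codimension, the limit is a $d$-dimensional submanifold outside a closed set of dimension at most $d-\e$. This bound is optimal: for every $d\ge2$ there are smooth elliptic Lagrangians in $\R^{d+20}$ with minimizers whose singular sets have dimension arbitrarily close to $d$.
\end{abstract}

\maketitle

\section{Introduction}

In the anisotropic Plateau problem one minimizes, among $d$-dimensional sets in $\R^N$ spanning a boundary, the integral of a Lagrangian $F$ that depends on the point and on the tangent plane. De Lellis, De Rosa and Ghiraldin \cite{DLDRG} proved a compactness principle for this problem in codimension one. If the class of competitors allows comparison with ``cups'', the limit of a minimizing sequence is carried by a rectifiable set $K$, and the energy is lower semicontinuous when $F$ is elliptic. For classes that allow deformations, analogous theorems in every codimension are due to Harrison and Pugh \cite{HP}, Fang and Kolasi\'nski \cite{FK}, De Philippis, De Rosa and Ghiraldin \cite{DPDRG20} and Labourie \cite{Lab21}.

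Much less is known about the singular set of $K$. For the area, the monotonicity formula implies that its dimension is at most $d-1$, and at most $d-2$ for minimizing integral currents \cite{Alm00}. The bound $d-2$ also holds for anisotropic minimizing currents of codimension one \cite{SSA}, but soap films have triple junctions and are not covered by that theory. For a general elliptic Lagrangian, the best available result is Almgren's theorem that the singular set is $\H^d$-negligible \cite{Alm68,Alm76}; see the introduction of the recent survey \cite{DR26}.

In this paper we improve the conclusion of the compactness principle and determine how far such an improvement can go. Under the hypotheses of \cite{DLDRG}, we show that $K$ is uniformly rectifiable. For elliptic Lagrangians and classes that allow deformations, we show in every codimension that the singular set has dimension at most $d-\e$, where $\e>0$ depends on $F$. One would like to replace $d-\e$ by $d-1$, as for the area. Our second theorem shows that this is false, and that no bound smaller than $d$ holds for all $F$, already for surfaces in $\R^{22}$. The examples are Lipschitz graphs which minimize both as sets and as integral currents. In particular, the bound of \cite{Alm00} does not extend to elliptic Lagrangians.

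The upper bound comes from porosity. This method was used for Lipschitz minimizers of quasiconvex integrals by Kristensen and Mingione \cite{KM}, and for free interfaces by De Philippis and Figalli \cite{DPF}. The dimension estimate of \cite{KM} has recently been extended to non-Lipschitz minimizers in \cite{DFKMS}, and a related argument of Almgren for lowering the dimension appears in \cite[Section 5]{White}. The regularity theorem for flat sets on which we rely is essentially Almgren's. We give a proof because we need uniform constants and have few competitors at our disposal.

For the examples, we first construct a map and then fit an integrand to the set of its gradients, as in \cite{SY,MS}. The closest earlier result is due to Guerra and Tione \cite{GT}, who found a Lipschitz minimizer $u:\R^2\to\R^6$ of a smooth strongly polyconvex integral which is not $C^1$. The new ingredient here is a self-similar map, singular on a Cantor set of any dimension in $(0,2)$, whose gradients lie in a set that is rigid with respect to the minors.

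We do not determine the best bound in codimension smaller than $20$. In particular, we do not know whether the singular set of an anisotropic soap film of codimension one always has dimension at most $d-1$.

Section~\ref{s2} contains the definitions and the statements. The compactness and regularity theorem is proved in Section~\ref{s3}, and the examples are constructed in Section~\ref{s4}. These two sections are independent.

\section{Notation and main results}\label{s2}

Let $1\le d<N$. We write $B_{y,r}$ for open balls, $U_r(A)$ for the open $r$-neighborhood of $A$, $|A|$ for the Lebesgue measure and $\omega_d$ for the volume of the unit $d$-ball. The Grassmannian of unoriented $d$-planes in $\R^N$ is $G$. If $K$ is $d$-rectifiable, $T_K(y)$ is its approximate tangent plane and $\tau_K(y)$ is a unit $d$-vector spanning it. The image of a $d$-vector $\tau$ under a linear map $L$ is written $L\tau$.

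A \emph{Lagrangian} is a continuous function $F:\R^N\times G\to[\lambda,\Lambda]$, with $0<\lambda\le\Lambda<\infty$. We extend $F(y,\cdot)$ to simple $d$-vectors as an even, $1$-homogeneous function, and set
\[
\FF(K,A):=\int_{K\cap A}F(p,T_K(p))\,d\H^d(p),\qquad \FF(K):=\FF(K,\R^N).
\]
The energy of the frozen Lagrangian $F(y,\cdot)$ is $\FF^y$. When $d=N-1$ we regard $F(y,\cdot)$ as a function of the normal vector, and $F^{**}(y,\cdot)$ is its convex envelope on $\R^N$.

\begin{definition}[Ellipticity, \cite{Alm68,Alm76}]
A \emph{test pair} $(S,D)$ consists of a closed flat $d$-disc $D$ and a compact $d$-rectifiable set $S\supset\pa D$ of finite measure which has no Lipschitz retraction onto $\pa D$. A Lagrangian $F$ of class $C^2$ is \emph{elliptic} if for every $R$ there is $\gamma>0$ such that
\begin{equation}\label{e:ell}
\FF^y(S)-\FF^y(D)\ge\gamma\big(\H^d(S)-\H^d(D)\big)
\end{equation}
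for all test pairs and all $|y|\le R$. When $d=N-1$, it is \emph{uniformly convex} if for every $R$ there is $\gamma>0$ such that $F(y,\cdot)-\gamma|\cdot|$ is convex for $|y|\le R$.
\end{definition}

Uniform convexity is the notion of ellipticity used in \cite{DLDRG}. It implies \eqref{e:ell}: apply \cite[Theorem 1.3]{DPDRG18} and the main theorem of \cite{DRK} to $F(y,\cdot)-\frac\gamma2|\cdot|$.

Fix a closed set $H\subset\R^N$, with complement $H^c$, and a class $\P$ of relatively closed $d$-rectifiable subsets of $H^c$. We always assume that
\[
m_0:=\inf\{\FF(K):K\in\P\}<\infty .
\]
If $K$ is relatively closed, $B\cc H^c$ is a ball and $\Omega$ is a connected component of $B\setminus K$, we put $\Gamma(\Omega):=(\overline\Omega\cap\pa B)\setminus K$. The nonempty sets of this form are relatively open and partition $\pa B\setminus K$. They are the equivalence classes of \cite[Definition 2.1]{DLDRG}.

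\begin{definition}[Classes of competitors, \cite{DLDRG,Lab21}]
A \emph{cup competitor} for $K$ in $B$ is a set $(K\setminus B)\cup(\pa B\setminus\Gamma(\Omega))$ with $\Gamma(\Omega)\neq\emptyset$. A \emph{deformed competitor} is a set $\vphi(K)$, where $\vphi$ is Lipschitz and is a uniform limit of maps joined to $\Id$ by $C^1$ isotopies that fix $\R^N\setminus B$.

The class $\P$ is a \emph{good class} (for $d=N-1$), respectively a \emph{deformation class}, if for all $K\in\P$, all $y\in K$ and a.e.\ $r<\dist(y,H)$,
\[
\inf\big\{\FF(J):J\in\P,\ J\setminus\overline{B_{y,r}}=K\setminus\overline{B_{y,r}}\big\}\le\FF(L)
\]
for every cup competitor, respectively deformed competitor, $L$ for $K$ in $B_{y,r}$.

It is a \emph{Lipschitz class} if $m_0\le\FF(\vphi(K))$ for every $K\in\P$ and every Lipschitz map $\vphi:K\to H^c$ that is homotopic in $H^c$ to the inclusion, by a homotopy which moves only points of a compact subset of $K$.
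\end{definition}

\begin{definition}[Uniform rectifiability and singular set]
A relatively closed set $K\subset H^c$ is \emph{locally uniformly rectifiable with constant $M$} if the following holds whenever $y\in K$ and $B_{y,4r}\subset H^c$. There is a compact set $E\subset\overline{B_{y,2r}}$, with $E\cap B_{y,r}=K\cap B_{y,r}$, such that for all $p\in E$ and $0<t\le r$
\[
\H^d(E\cap B_{p,t})\le Mt^d\qquad\text{and}\qquad \H^d(E\cap B_{p,t}\cap\Sigma_{p,t})\ge M^{-1}t^d
\]
for some $M$-Lipschitz graph $\Sigma_{p,t}$ over a $d$-plane. We denote by $\Sing(K)$ the set of points of $K$ near which $K$ is not a $d$-dimensional $C^1$ submanifold.
\end{definition}

Our first theorem is the following. Its convergence assumption always holds along a subsequence.

\begin{theorem}\label{t:main}
Let $\{K_j\}\subset\P$ satisfy $\FF(K_j)\to m_0$. Assume that the measures $F(\cdot,T_{K_j})\H^d\res K_j$ converge weakly$^*$ in $H^c$ to $\mu$, and let $K=\spt\mu\subset H^c$.
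\begin{itemize}
\item[(a)] If $d=N-1$ and $\P$ is a good class, then $K$ is locally uniformly rectifiable, with a constant depending only on $F$. Moreover $\mu=\theta\H^d\res K$ with $\theta\ge F^{**}(\cdot,T_K)$.
\item[(b)] Assume one of the following:
\begin{itemize}
\item[(I)] $d=N-1$, $F$ is uniformly convex, and $\P$ is a good class and a deformation class;
\item[(II)] $d$ is arbitrary, $F$ is elliptic, and $\P$ is a Lipschitz class.
\end{itemize}
Then $\mu=F(\cdot,T_K)\H^d\res K$, and for every $R$ there are $\e,C>0$, depending only on $F$ and $R$, with this property. If $y\in K$, $B_{y,2r}\subset B_{0,R}\setminus H$ and $0<t<r$, then
\begin{equation}\label{e:cover}
\Sing(K)\cap B_{y,r}\ \text{ is covered by at most }C(r/t)^{d-\e}\text{ balls of radius }t.
\end{equation}
In particular $\dim_{\H}(\Sing(K)\cap B_{0,R})\le d-\e$.
\end{itemize}
\end{theorem}

Part (a) has the hypotheses of \cite[Theorem 2.5]{DLDRG} and contains its conclusions. Case (I) has the hypotheses of \cite[Proposition 2.10]{DLDRG}. The formula for $\mu$ in (b) is known \cite{DLDRG,Lab21}, and the new assertion there is \eqref{e:cover}. If $F$ does not depend on the point, scaling shows that $\e$ and $C$ do not depend on $R$.

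\begin{remark}
Cups alone give no regular points. Let $F\equiv1$, $H^c=B_{0,1}$, and let $K$ be the part in $H^c$ of the graph of a nowhere $C^1$ function with small Lipschitz constant. Since a disc has less area than a hemisphere, $\{K\}$ is a good class.
\end{remark}

We call a rectifiable set $K\subset H^c$ \emph{$\FF$-minimal} if $\H^d\res K$ is locally finite in $H^c$, has support $K$ there, and $\FF(K,B)\le\FF(\vphi(K\cap B))$ for every ball $B\cc H^c$ and every Lipschitz map $\vphi:\R^N\to\R^N$ with $\vphi=\Id$ outside $B$ and $\vphi(B)\subset B$.

\begin{proposition}\label{p:minimal}
If $F$ is elliptic, \eqref{e:cover} holds for every $\FF$-minimal set.
\end{proposition}

This applies to the solutions of the Harrison--Pugh problem found in \cite[Theorem 2.7]{DLDRG}, and to those of the Reifenberg problem in \cite{DPDRG20,FK,Lab22}. Our second theorem shows that the dependence of $\e$ on $F$ cannot be removed.

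\begin{theorem}\label{t:example}
Let $d\ge2$, $N\ge d+20$ and $s\in(d-2,d)$. There is a norm $F$ on $\Lambda_d\R^N$ which is $C^\infty$ away from $0$, is elliptic as a Lagrangian, and is such that $F-\gamma|\cdot|$ is convex for some $\gamma>0$, with the following property. For some bounded convex open set $\Omega\subset\R^d$ and some Lipschitz map $u:\overline\Omega\to\R^{N-d}$, the graphs $K$ of $u|_\Omega$ and $H$ of $u|_{\pa\Omega}$ satisfy:
\begin{itemize}
\item[(a)] $K$ minimizes $\FF$ in a Lipschitz class;
\item[(b)] the current carried by $K$ minimizes the $F$-mass among compactly supported integral currents with the same boundary;
\item[(c)] $\dim_\H\Sing(K)=s$.
\end{itemize}
When $d=2$, the set $H$ is a smooth closed curve.
\end{theorem}

\begin{remark}
The same map $u$ minimizes $\int W(Du)$, where $W$ is a smooth, uniformly convex function of the minors; see Lemma~\ref{l:convex}. Thus Lipschitz minimizers of strongly polyconvex integrals also satisfy no dimension bound below $d$ that is independent of the integrand, which complements \cite{KM}.
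\end{remark}

\section{Proof of Theorem \ref{t:main}}\label{s3}

We first pass the comparison with cups to the limit, which gives (a). We then isolate three properties shared by the sets in (b) and by $\FF$-minimal sets, and show that they force regularity in flat balls. Uniform rectifiability supplies flat balls at all locations and scales, and \eqref{e:cover} follows. We use the following known results.

\begin{itemize}
\item[(Q1)] \cite[Lemma 3.1, Proposition 2.10]{DLDRG}. In the setting of (a), there is $C=C(F)$ such that $C^{-1}r^d\le\mu(B_{y,r})\le Cr^d$ for $y\in K$ and $r<\dist(y,H)$. Hence $\mu=\theta\H^d\res K$ with $\theta$ between two positive constants. In case (I), $\theta=F(\cdot,T_K)$.
\item[(Q2)] \cite[Section 1.2, ``Direct method'']{Lab21}, with ambient space $H^c$ and empty sliding boundary. In case (II), $\mu=F(\cdot,T_K)\H^d\res K$ and $K$ is $\FF$-minimal. Elliptic Lagrangians are admissible there by \cite[Section 1.3]{Lab22}.
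\item[(Q3)] \cite[Theorem 2.11, Proposition 4.1]{DS00}. An $\FF$-minimal set, being quasiminimal with constant $\Lambda/\lambda$, is locally uniformly rectifiable with $M=M(N,\Lambda/\lambda)$.
\item[(Q4)] \cite{Orp}. Let $E$ be closed and Ahlfors $d$-regular. Suppose that, for some $c>0$ and all $p\in E$, $t<\operatorname{diam}E$, the projections of $E\cap B_{p,t}$ on all planes in some ball of radius $c$ in $G$ have measure at least $ct^d$. Then $E$ has big pieces of Lipschitz graphs, with constants depending only on these data.
\item[(Q5)] If $K$ is locally uniformly rectifiable with constant $M$ and $\delta>0$, there is $\kappa=\kappa(\delta,M,N)>0$ as follows. If $y\in K$ and $B_{y,4r}\subset H^c$, there are $p\in K\cap B_{y,r/2}$, $t\in[\kappa r,r/2]$ and an affine $d$-plane $P$ with $K\cap B_{p,t}\subset U_{\delta t}(P)$.
\end{itemize}
The last statement is a consequence of the weak geometric lemma \cite[Part I]{DS93}. The pairs $(p,t)$ with no such plane have $\H^d\otimes\frac{dt}t$-measure at most $Cr^d$, while all the pairs under consideration have measure at least $cr^d\log\frac1{2\kappa}$.

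\subsection{Proof of Theorem \ref{t:main}: uniform rectifiability}
Assume the hypotheses of (a). Fix $y\in K$, choose $y_j\in K_j$ with $y_j\to y$, and let $K_j':=K_j+y-y_j$. Call $\rho<\dist(y,H)$ \emph{admissible} if $\mu(\pa B_{y,\rho})=0$ and $K_j$ can be compared with cups in $B_{y_j,\rho}$ for all large $j$. Almost every $\rho$ is admissible.

\begin{lemma}[Cups in the limit]\label{l:cups}
Let $B=B_{y,\rho}$ with $\rho$ admissible, and let $\Omega$ be a component of $B\setminus K$ with $\Gamma(\Omega)\ne\emptyset$. There are components $\Omega_j$ of $B\setminus K_j'$ such that $\H^d(\Gamma(\Omega)\setminus\Gamma(\Omega_j))\to0$ and
\begin{equation}\label{e:cup}
\mu(B)\le\Lambda\liminf_j\H^d(\pa B\setminus\Gamma(\Omega_j))\le\Lambda\H^d(\pa B\setminus\Gamma(\Omega)).
\end{equation}
\end{lemma}

\begin{proof}
This is a variant of \cite[Section 3.2, Step 2]{DLDRG}. Cover $\Omega\cup\Gamma(\Omega)$ by countably many balls $B^i\cc H^c\setminus K$ centered in it. The convex sets $W^i:=B^i\cap B$ lie in $\Omega$, and $\H^d(K_j'\cap B^i)\to0$ for each $i$. The perimeters in $W^i$ of the components of $W^i\setminus K_j'$ add up to at most $2\H^d(K_j'\cap W^i)$. By the relative isoperimetric inequality, the indicator function of the largest component $W^i_j$ tends to $1$ in the norm of $BV(W^i)$. Its trace therefore tends to $1$ in $L^1$, and so
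\[
\H^d\big((B^i\cap\pa B)\setminus(\overline{W^i_j}\setminus K_j')\big)\to0 .
\]
If $W^i$ meets $W^k$, then $W^i_j$ meets $W^k_j$ for large $j$. Let $\Omega_j$ be the component containing $W^1_j$. Since $\Omega$ is connected, for each $i$ we have $W^i_j\subset\Omega_j$ for large $j$. This proves the first assertion. Comparison with the cup gives
\[
\FF(K_j,B_{y_j,\rho})\le\Lambda\H^d(\pa B\setminus\Gamma(\Omega_j))+\FF(K_j)-m_0,
\]
and \eqref{e:cup} follows.
\end{proof}

Let $y\in K$, $B_{y,2t}\subset H^c$, and let $\delta$ be small. By (Q1), $|U_{\delta t}(K)\cap B_{y,t}|\le C\delta t^N$. Hence there is an admissible $\rho\in(t/2,t)$ with $\H^d(\pa B_{y,\rho}\cap U_{\delta t}(K))\le C\delta t^d$. If the rest of the sphere lay in a single $\Gamma(\Omega)$, then \eqref{e:cup} would give $\mu(B_{y,\rho})\le C\delta t^d$. We fix $\delta=\delta(F)$ so that this contradicts (Q1). Then two different components of $B_{y,\rho}\setminus K$ contain balls of radius $\delta t/2$. This is a local form of Semmes' Condition B, cf.\ \cite{DS93}.

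Every segment joining these two balls meets $K$. Thus, for all unit vectors $\nu$ within $c\delta$ of the direction joining their centers, the projection of $K\cap B_{y,t}$ on $\nu^\perp$ contains a disc of radius $\delta t/4$.

Now let $B_{y,4r}\subset H^c$ and $E:=(K\cap B_{y,r})\cup\pa B_{y,r}$. The set $E$ satisfies the hypotheses of (Q4). Indeed, for $p\in E$ and $t<2r$, we use a piece of the sphere if $\dist(p,\pa B_{y,r})<t/2$, and otherwise we use (Q1) and the preceding paragraph in $B_{p,t/2}$. Hence $K$ is locally uniformly rectifiable.

\subsection{Proof of Theorem \ref{t:main}: the density}
Along a subsequence, the varifolds $V_j:=\H^d\res K_j\otimes\delta_{T_{K_j}}$ converge in $H^c$ to a varifold $V$. By (Q1) we can write $V=\H^d\res K\otimes V_y$, with finite measures $V_y$ on $G$, and $\theta(y)=\int F(y,\cdot)\,dV_y$. We claim that for $\H^d$-a.e.\ $y\in K$, with unit normal $\nu$,
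\begin{equation}\label{e:jensen}
\int g\,dV_y\ge g(\nu)\qquad\text{for all even, convex, $1$-homogeneous }g:\R^N\to\R .
\end{equation}
The choice $g=F^{**}(y,\cdot)$ then completes the proof of (a).

Let $y$ be a Lebesgue point of $y\mapsto V_y$ at which $K$ has an approximate tangent plane. Fix a small $\delta>0$. By the lower density bound, for small admissible $\rho$ and $B=B_{y,\rho}$ we have $K\cap\overline B\subset\{p:|(p-y)\cdot\nu|<\delta\rho\}$. Let $\Omega^\pm$ be the components of $B\setminus K$ containing the two remaining caps, and let $\Omega^\pm_j$ be given by Lemma~\ref{l:cups}. If $\Omega_j^+=\Omega_j^-$ for infinitely many $j$, then \eqref{e:cup} gives $\mu(B)\le C\delta\rho^d$, against (Q1). So for large $j$ the sets $\Gamma(\Omega_j^\pm)$ are disjoint, and the trace of $\Omega_j^+$ on $\pa B$ differs from the upper hemisphere by a set of measure at most $C\delta\rho^d$.

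By the divergence theorem, the integral of the inner normal over $B\cap\pa^*\Omega_j^+$ is within $C\delta\rho^d$ of $\omega_d\rho^d\nu$. Since $B\cap\pa^*\Omega^+_j\subset K_j'$, Jensen's inequality yields
\[
\int_{K_j'\cap B}g(\nu_{K_j'})\,d\H^d\ge\omega_d\rho^dg(\nu)-C_g\delta\rho^d .
\]
Letting $j\to\infty$, $\rho\to0$ and $\delta\to0$ proves \eqref{e:jensen}.

In case (I), equality holds in \eqref{e:jensen} for $g=F(y,\cdot)$, by (Q1). If $h$ is smooth on $G$, then $F(y,\cdot)\pm sh$ extends to a convex function for small $s>0$. Hence $\int h\,dV_y=h(T_K(y))$, that is,
\begin{equation}\label{e:varifold}
V=\H^d\res K\otimes\delta_{T_K}\qquad\text{in case (I)}.
\end{equation}

\subsection{Three properties of the limit}
Write $p=(x,z)\in\R^d\times\R^{N-d}$, and let $\pi$ be the projection on $P_0:=\{z=0\}$, which we identify with $\R^d$. Put $D_t:=\{|x|\le t,\ z=0\}$ and $\CC_t:=\{|x|<t,\ |z|<1\}$. We say that $K$ is \emph{$\delta$-flat} if
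\[
B_{0,12}\subset H^c,\qquad K\cap B_{0,\delta}\ne\emptyset,\qquad K\cap B_{0,8}\subset\{|z|\le\delta\}.
\]

\begin{lemma}\label{l:three}
Let $K$ be $\FF$-minimal, or be the limit set in case {\rm(I)}. There are $M$ and $\delta_0\in(0,\frac14)$, depending only on $F$, such that the following hold.
\begin{itemize}
\item[(R1)] $K$ is locally uniformly rectifiable with constant $M$.
\item[(R2)] Let $B\cc H^c$ be a ball centered on $K$. Let $\Phi$ be smooth, equal to $\Id$ outside a compact subset of $B$, and such that $(1-s)\Id+s\Phi$ is a diffeomorphism for $0\le s<1$. Let $A\subset B$ be open, possibly empty, with $\Phi(A)$ contained in a $d$-plane. Then
\[
\FF(K,B)\le\FF(\Phi(A))+\int_{K\cap B\setminus A}F(\Phi,D\Phi\,\tau_K)\,d\H^d .
\]
\item[(R3)] If, after a similarity, $K$ is $\delta_0$-flat and $1\le t\le3$, there is no Lipschitz map $\varrho:\R^N\to D_t$ with $\varrho(x,z)=(x,0)$ for $|x|=t$ and $\varrho(K\cap\overline{\CC_t})\subset\pa D_t$.
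\end{itemize}
\end{lemma}

\begin{proof}
Property (R1) is (Q3) or part (a). For a minimal set, (R2) follows from the area formula. In case (I), $\Phi(K_j)$ is a deformed competitor for $K_j$ in balls close to $B$ and centered on $K_j$. Hence $m_0\le\FF(K_j)+\FF(\Phi(A))+\int h\,dV_j$, where
\[
h(p,\tau):=1_{\R^N\setminus A}(p)\,F(\Phi(p),D\Phi(p)\tau)-F(p,\tau).
\]
This function is upper semicontinuous with compact support, so \eqref{e:varifold} gives (R2).

Suppose that $\varrho$ is as in (R3). On the slab $\{|z|\le\delta_0\}$ define a Lipschitz map by
\[
\vphi(x,z):=\begin{cases}\varrho(x,z)&\text{if }|x|\le t,\\ \big(x,(|x|-t)z/\delta_0\big)&\text{if }t\le|x|\le t+\delta_0,\\ (x,z)&\text{if }|x|\ge t+\delta_0.\end{cases}
\]
If $K$ is minimal, extend $\vphi$ to a Lipschitz map which sends $\overline{B_{0,5}}$ into itself and is the identity elsewhere. The set $K\cap\CC_{t+\delta_0}\setminus\CC_t$ is covered by $C\delta_0^{1-d}$ balls of radius $\delta_0$. So minimality and (R1) give $c\le\FF(K,\CC_{t+\delta_0})\le C\delta_0$, which is false for small $\delta_0$.

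In case (I), take $y\in K\cap B_{0,\delta_0}$ and $B=B_{y,\rho}$ with $\rho\in(6,7)$ admissible. For small $\delta_0$, \eqref{e:cup} and (Q1) show that $(K\cap B)\cup\pa B$ separates the points $(0,\pm1)$. The homotopy $(1-s)\Id+s\vphi$, extended by the identity on $\pa B$, avoids these points. By Borsuk's separation theorem, $\vphi(K\cap B)\cup\pa B$ still separates them. This is absurd, because it misses the segment between them.
\end{proof}

By (Q2), part (b) and Proposition~\ref{p:minimal} both reduce to proving \eqref{e:cover} when $F$ is elliptic and $K$ satisfies (R1)--(R3). We assume this from now on, and work in $B_{0,R}$. Constants depend only on $F$ and $R$.

\subsection{Regularity in flat balls}
To \emph{normalize at scale} $r\le1$ means to apply a similarity of ratio $1/r$ under which the preimage of $B_{0,12}$ lies in $B_{0,R}$. We keep the names $K$ and $F$. Properties (R1)--(R3) and \eqref{e:ell} are preserved, and $|D_pF|+|D_pD_TF|\le Cr$ on $B_{0,12}\times G$. We set $F^0:=F(0,\cdot)$ and
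\[
f(A):=F^0\big((e_1,Ae_1)\wedge\dots\wedge(e_d,Ae_d)\big),\qquad A\in\R^{(N-d)\times d}.
\]
On $K$, let $J:=|\pi\tau_K|$ and $\sigma:=\|T_K-P_0\|$, so that $\sigma^2$ is comparable to $1-J$. Let $n(x)$ be the number of points of $K\cap\overline{\CC_3}$ above $x$. By the area formula,
\begin{equation}\label{e:excess}
e(t):=\H^d(K\cap\CC_t)-\omega_dt^d=\int_{K\cap\CC_t}(1-J)\,d\H^d+\int_{D_t}(n-1)\,dx .
\end{equation}

\begin{lemma}[Caccioppoli inequality]\label{l:cacc}
If $K$ is $\delta_0$-flat after a normalization at scale $r$, then $n\ge1$ on $D_3$ and
\[
e(1)\le C\int_{K\cap\CC_2}|z|^2\,d\H^d+Cr .
\]
\end{lemma}

\begin{proof}
If the compact set $\pi(K\cap\overline{\CC_3})$ missed an interior point of $D_3$, composing $\pi$ with the radial projection from that point would contradict (R3). So $n\ge1$.

We adapt the argument of Evans \cite{Evans}. Let $1\le s<t\le2$. Let $\zeta(x)$ be a smooth cutoff, equal to $1$ for $|x|\le s$ and to $0$ for $|x|\ge t$, with $|\nabla\zeta|\le2/(t-s)$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
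\[
\Phi(x,z):=\big(x,z-\zeta(x)\chi(|z|)z\big),\qquad\Psi(x,z):=\big(x,\zeta(x)\chi(|z|)z\big).
\]
Put $K':=K\cap\CC_t\setminus\CC_s$, $\tau:=\tau_K$ and $a:=|z||\nabla\zeta|$. Since $z\otimes\nabla\zeta$ has rank at most one, $|D\Phi\,\tau|+|D\Psi\,\tau|\le C(1+a)$ on $K'$. Property (R2) with $A=\CC_s$ gives
\begin{equation}\label{e:c1}
\FF^0(K,\CC_s)+\int_{K'}F^0(\tau)\le\FF^0(D_s)+\int_{K'}F^0(D\Phi\,\tau)+Cr+C\int_{K'}a^2 .
\end{equation}

Let $S:=\Psi(K\cap\overline{\CC_t})$, which contains $\pa D_t$. A Lipschitz retraction of $S$ onto $\pa D_t$, extended to a map $\R^N\to D_t$ and composed with $\Psi$, would contradict (R3). So $(S,D_t)$ is a test pair. As $S$ contains $K\cap\CC_s$ and projects onto $D_t$, we have $\H^d(S)-\H^d(D_t)\ge e(s)$. Ellipticity gives
\begin{equation}\label{e:c2}
\gamma e(s)\le\FF^0(K,\CC_s)+\int_{K'}F^0(D\Psi\,\tau)-\FF^0(D_t).
\end{equation}
Set $I:=F^0(D\Phi\,\tau)+F^0(D\Psi\,\tau)-F^0(\tau)-F^0(\pi\tau)$. From \eqref{e:c1}, \eqref{e:c2} and the area formula,
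\[
\gamma e(s)\le\int_{K'}(I+Ca^2)+\Lambda\int_{D_t\setminus D_s}(n-1)+Cr .
\]
Where $a\le1$ and $T_K$ is the graph of a matrix $A$ with $|A|\le1$, Taylor's formula gives
\[
I=J\big[f((1-\zeta)A-z\otimes\nabla\zeta)+f(\zeta A+z\otimes\nabla\zeta)-f(A)-f(0)\big]\le C(|A|^2+a^2).
\]
Elsewhere $1-J+a^2\ge c$ and $I\le C(1+a)$. In both cases $I\le C(1-J+a^2)$, so by \eqref{e:excess}
\[
e(s)\le C\big(e(t)-e(s)\big)+\frac C{(t-s)^2}\int_{K\cap\CC_2}|z|^2+Cr .
\]
We add $Ce(s)$ to both sides and apply the iteration lemma \cite[Lemma 6.1]{Giusti}.
\end{proof}

The next lemma is a form of Allard's strong constancy lemma \cite{All86}. Let $q:=(d+1)/d$.

\begin{lemma}\label{l:allard}
Let $w\in L^1(\R^d)$ satisfy $\|w\|_{L^1}\le\alpha$ and $|\int w\,\pa_k\psi|\le\alpha\|\psi\|_\infty+\beta\|\nabla\psi\|_\infty$ for all $k$ and all $\psi\in C_c^\infty(\R^d)$. Then $w=w'+w''$, where $w'$ is a sum of $d+1$ convolutions of fixed kernels in $L^1\cap L^q$ with measures of mass at most $\alpha$, and $|\{|w''|>s\}|\le C\beta/s$ for all $s>0$.
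\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, $\pa_kw=m_k+\sum_l\pa_lm_{kl}$ with measures of masses at most $\alpha$ and $\beta$, respectively. Take $w':=(1-\Delta)^{-1}(w-\sum_k\pa_km_k)$. The kernel of $(1-\Delta)^{-1}$ and its gradient belong to $L^1\cap L^q$. Then $w''=-\sum_{k,l}\pa_k\pa_l(1-\Delta)^{-1}m_{kl}$. The weak $(1,1)$ estimate for these Calder\'on--Zygmund operators applies to the mollifications of $w''\in L^1$, and passes to the limit.
\end{proof}

For $y\in K$ with $B_{y,20r}\subset B_{0,R}\setminus H$, define
\[
E(y,r):=\sqrt r+\min_P\ r^{-d-2}\int_{K\cap B_{y,10r}}\dist(p,P)^2\,d\H^d(p),
\]
where $P$ ranges over affine $d$-planes. If $E(y,r)$ is small and $P$ is optimal, the lower density bound in (R1) gives
\begin{equation}\label{e:height}
\dist(p,P)\le C\,r\,E(y,r)^{1/(d+2)}\qquad\text{for all }p\in K\cap B_{y,9r}.
\end{equation}

\begin{lemma}[Decay]\label{l:decay}
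There are $\eta_0>0$ and $\vartheta\in(0,\frac1{40})$ such that $E(y,r)\le\eta_0^2$ implies $E(y,\vartheta r)\le\frac12E(y,r)$.
\end{lemma}

\begin{proof}
The number $\vartheta$ is chosen at the end. Suppose that the conclusion fails along a sequence of sets, points and radii with $\eta^2:=E(y,r)\to0$. We omit the index of the sequence. Normalize at scale $r\le\eta^4$, so that the optimal plane is $P_0$ and $\pi(y)=0$. Along a subsequence the functions $f$ converge in $C^2_{\rm loc}$ to some $f_\infty$. By \eqref{e:height}, $K$ is $\delta$-flat with $\delta\to0$. Write $K^1:=K\cap\CC_1$. Lemma~\ref{l:cacc} gives
\[
\int_{K^1}|z|^2\le\eta^2,\qquad\int_{K^1}\sigma^2+\int_{D_1}(n-1)\le Ce(1)\le C\eta^2 .
\]
Choose a Borel map $v$ on $D_1$ with $(x,\eta v(x))\in K\cap\overline{\CC_1}$. Then $\|v\|_{L^2}\le1$ and $|v|\le\delta/\eta$. By \eqref{e:excess}, for every bounded Borel function $\phi$,
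\begin{equation}\label{e:replace}
\Big|\int_{K^1}\phi\,d\H^d-\int_{D_1}\phi(x,\eta v(x))\,dx\Big|\le C\eta^2\sup_{K^1}|\phi| .
\end{equation}

\medskip
\emph{Step 1: the first variation.} For a smooth vector field $X$ put $\mathcal V(X):=\frac d{ds}\big|_{s=0}F^0((\Id+sDX)\tau_K)$. Suppose that $X$ vanishes for $x$ outside a compact subset of $\{|x|<1\}$. After a cutoff in $z$, property (R2) with $A=\emptyset$ gives
\begin{equation}\label{e:stat}
\Big|\int_{K^1}\mathcal V(X)\Big|\le C\eta^4\|X\|_{C^1(\CC_1)} .
\end{equation}
Where $T_K$ is the graph of a matrix $A$ with $|A|\le1$, write $X=(X',X'')$, $L':=D_xX'+D_zX'A$ and $L'':=D_xX''+D_zX''A$. Differentiating $\det(\Id+sL')\,f\big((A+sL'')(\Id+sL')^{-1}\big)$ we find
\[
\mathcal V(X)=J\big[f(A)\tr L'+Df(A):(L''-AL')\big].
\]
At the other points $\sigma\ge c$, and we set $A:=0$. Hence, a.e.\ on $K^1$,
\begin{align}
\mathcal V(\phi e_k)&=f(0)\Big(\pa_{x_k}\phi+\sum_iA_{ik}\pa_{z_i}\phi\Big)+O\big(\sigma|\nabla_x\phi|+\sigma^2|\nabla_z\phi|\big),\quad k\le d,\label{e:hor}\\
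\mathcal V\big((0,\psi(x))\big)&=J\,Df(0):D\psi+D^2f(0)[A,D\psi]+O\big(\sigma\,\omega(\sigma)|D\psi|\big),\label{e:ver}
\end{align}
where $\omega$ is a fixed modulus of continuity.

\medskip
\emph{Step 2: $v$ is precompact in $L^2(D_{1/2})$.} Let $g$ be smooth with $\|g\|_{C^1}<\infty$, and let $\psi\in C^\infty_c(\{|x|<1\})$. Use $\phi=\psi(x)g(z/\eta)$ in \eqref{e:hor}. By \eqref{e:stat} and \eqref{e:replace},
\begin{equation}\label{e:bv}
\begin{split}
\Big|\int g(v)\,\pa_k\psi\,dx\Big|\le{}&\frac C\eta\|\psi\|_\infty\int_{K^1}\sigma|\nabla g(z/\eta)|\\
&+C\|\nabla\psi\|_\infty\Big(\int_{K^1}\sigma|g(z/\eta)|+\eta^2\|g\|_{C^1}\Big).
\end{split}
\end{equation}
We apply Lemma~\ref{l:allard} to $w=\zeta g(v)$, where $\zeta$ is a fixed cutoff equal to $1$ on $D_{1/2}$.

For fixed $g$, \eqref{e:bv} allows us to take $\alpha$ bounded and $\beta\to0$. Then $w'$ is precompact in $L^1_{\rm loc}$ and $w''\to0$ in measure. Taking for $g$ truncations of the coordinates, we obtain a subsequence along which $v$ converges in measure on $D_{1/2}$ to some $v_\infty$.

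Next let $1\le h\le\delta/\eta$. Choose $0\le g\le1$ vanishing on $B_{0,h}$, equal to $1$ outside $B_{0,2h}$, with $|\nabla g|\le2/h$. The set $K^1\cap\{|z|>h\eta\}$ has measure at most $h^{-2}$, so the integral of $\sigma$ over it is at most $C\eta/h$. As $\eta\le1/h$, we can take $\alpha=Ch^{-2}$ and $\beta=C\eta/h$. Therefore
\[
|D_{1/2}\cap\{|v|>2h\}|\le Ch^{-2q}+C\eta/h .
\]
The set on the left is empty for $h>\delta/\eta$. Integrating in $h$, we get for all $h_0\ge1$
\[
\int_{D_{1/2}\cap\{|v|>2h_0\}}|v|^2\le Ch_0^{2-2q}+C\delta .
\]
Since $\delta\to0$, it follows that $v\to v_\infty$ in $L^2(D_{1/2})$.

\medskip
\emph{Step 3: the limit system.} Let $\psi\in C_c^\infty(\{|x|<\frac12\})$. The choice $\phi=\psi(x)z_i$ in \eqref{e:hor} shows that
\[
\frac1\eta\int_{K^1}A_{ik}\,\psi\to-\int v_{\infty,i}\,\pa_k\psi\,dx .
\]
The limit is bounded by $C\|\psi\|_{L^2}$, so $v_\infty\in W^{1,2}$. In \eqref{e:ver}, with $\psi$ vector valued, we have $\int_{K^1}J\,D\psi=\int(n-1)D\psi=O(\eta^2)$ and $\int_{K^1}\sigma\omega(\sigma)=o(\eta)$. Dividing by $\eta$ we obtain
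\[
\int D^2f_\infty(0)[Dv_\infty,D\psi]\,dx=0 .
\]
Applying \eqref{e:ell} to the graphs of $s\psi$ and letting $s\to0$ gives $\int D^2f_\infty(0)[D\psi,D\psi]\ge\gamma\int|D\psi|^2$. By the interior estimates for elliptic systems with constant coefficients, there is an affine map $\ell$ with $|v_\infty(x)-\ell(x)|\le C|x|^2$ on $D_{1/4}$.

We use the graph of $\eta\ell$ as a competitor plane in $E(y,\vartheta r)$. By Step 2 and \eqref{e:replace} with $\phi=|z-\eta\ell(x)|^2\,1_{\CC_{10\vartheta}}$,
\[
\limsup\eta^{-2}E(y,\vartheta r)\le\sqrt\vartheta+C\vartheta^2 .
\]
The constant $C$ does not depend on $\vartheta$. We fix $\vartheta$ so that the right side is less than $\frac12$, a contradiction.
\end{proof}

\begin{lemma}\label{l:epsreg}
There is $\delta_1>0$ such that, if $p\in K$, $t\le\delta_1$, $B_{p,t}\subset B_{0,R}\setminus H$ and $K\cap B_{p,t}\subset U_{\delta_1t}(P)$ for an affine $d$-plane $P$, then $\Sing(K)\cap B_{p,t/2}=\emptyset$.
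\end{lemma}

\begin{proof}
Decrease $\eta_0$ so that \eqref{e:height} gives $\delta_0$-flatness when $E\le\eta_0^2$. Let $r_k:=\vartheta^kt/40$. For small $\delta_1$, every $y\in K\cap B_{p,t/2}$ satisfies $E(y,r_0)\le\eta_0^2$, hence $E(y,r_k)\le2^{-k}\eta_0^2$. Let $P_k(y)$ be optimal planes. By \eqref{e:height}, the set $K\cap B_{y,9r_k}$ lies within $Cr_k(r_k/t)^\alpha$ of $P_k(y)$, for a fixed $\alpha>0$. By Lemma~\ref{l:cacc}, every point of the disc of radius $3r_k$ in $P_k(y)$ centered at the projection of $y$ is the projection of a point of this set.

Consequently the angle between $P_k(y)$ and $P_{k+1}(y)$ is at most $C(r_k/t)^\alpha$. The same holds for $P_k(y)$ and $P_k(y')$ when $|y-y'|\le r_k$. So $P_k(y)$ converges to a plane $P(y)\ni y$ whose direction is $\alpha$-H\"older in $y$, and $\dist(y',P(y))\le Ct^{-\alpha}|y-y'|^{1+\alpha}$. For large $k$, the projection on $P_k(y)$ is therefore injective on $K\cap B_{y,9r_k}$, and it covers the disc above. Thus $K$ is a $C^{1,\alpha}$ graph near $y$.
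\end{proof}

\subsection{Proof of Theorem \ref{t:main}(b) and of Proposition \ref{p:minimal}}
By (Q5), applied at radius $\min\{t,\delta_1\}$, and Lemma~\ref{l:epsreg}, there is $\kappa\in(0,1)$ with the following property. If $p\in K$ and $B_{p,4t}\subset B_{0,R}\setminus H$, then $B_{p,t}\setminus\Sing(K)$ contains a ball of radius $\kappa t$ centered on $K$.

Let $y,r$ be as in \eqref{e:cover}, $\Sigma:=\Sing(K)\cap B_{y,r}$ and $m(t):=\H^d(K\cap U_t(\Sigma))$. For $t\le r/20$, take a maximal $2t$-separated subset $\{p_1,\dots,p_{k(t)}\}$ of $\Sigma$. By (R1), $m(t)$ is comparable to $k(t)t^d$. The balls $B_{p_i,t}$ are disjoint, and each contains a ball of radius $\kappa t/2$ which is centered on $K$ and misses $U_{\kappa t/2}(\Sigma)$. Hence
\[
m(t)-m(\kappa t/2)\ge c\,k(t)t^d\ge c'm(t).
\]
Iterating gives $m(t)\le Cr^d(t/r)^\e$ for some $\e>0$. Thus $k(t)\le C(r/t)^{d-\e}$, which implies \eqref{e:cover}. \qed

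\section{Proof of Theorem \ref{t:example}}\label{s4}

We construct a map $u$ whose gradients lie in a compact set $\G$, and a Lagrangian which dominates the Jacobian of the horizontal projection, with equality on the planes with slope in $\G$. The graph of $u$ is then a minimizer. The work lies in choosing $\G$ so that this Lagrangian can be smooth and elliptic.

\subsection{The map}
Identify $\R^2$ with $\mathbb C$. Choose $\rho\in(0,\frac12)$ with $\log4/\log(1/\rho)=s-d+2$, and put $a:=\frac12-\rho$ and $\delta:=\rho a/2$. Let $Q:=[-1,1]^2$, and let $S_1,\dots,S_4$ be the maps $z\mapsto(\pm\frac12,\pm\frac12)+\rho z$. For words $w$ in the letters $1,\dots,4$, of length $|w|$, define
\[
S_\emptyset:=\Id,\quad S_{wj}:=S_w\circ S_j,\qquad c_\emptyset:=0,\quad c_{wj}:=j+\tfrac1{10}c_w\in[j,j+\tfrac12].
\]
The Cantor set $\mathsf C:=\bigcap_n\bigcup_{|w|=n}S_w(Q)$ lies in the interior of $Q$ and has dimension $s-d+2$.

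For $0<r\le\delta$, let $I^r$ be the open $r$-neighborhood of $[-1,-1+a]\cup[-a,a]\cup[1-a,1]$, and set
\[
R_1^r:=(-1-r,1+r)\times I^r,\qquad R_2^r:=I^r\times(-1-r,1+r),\qquad O^r:=R_1^r\cup R_2^r .
\]
Thus $O^r$ is the $r$-neighborhood, in the maximum norm, of $Q\setminus\bigcup_j\operatorname{int}S_j(Q)$. Let $Q':=(1+\delta)Q\supset O^\delta$. The squares $S_j(Q')$ are disjoint and contained in $Q$, because $\rho\delta<a$. The squares $S_jS_l(Q')$ miss $O^\delta$, because $\rho(a-\rho\delta)\ge\delta$. Therefore
\begin{equation}\label{e:overlap}
S_w(O^\delta)\cap S_{w'}(O^\delta)\neq\emptyset,\quad w\ne w'\quad\Longrightarrow\quad w'=wj\ \text{ or }\ w=w'j\ \text{ for some }j .
\end{equation}

Take $\phi\in C_c^\infty((-1-\frac\delta4,1+\frac\delta4))$ with $\phi=1$ on $[-1,1]$ and $\int\phi=0$. Let $\phi_*(r):=\phi(\frac{r-1/2}\rho)+\phi(\frac{r+1/2}\rho)$. Then $\int\phi_*=0$, and $\phi-\phi_*$ is supported in $I^{\delta/4}$. The functions
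\[
t_1(z):=(\phi-\phi_*)(z_2)\int_{-\infty}^{z_1}\phi_*,\qquad t_2(z):=(\phi-\phi_*)(z_1)\int_{-\infty}^{z_2}\phi
\]
satisfy $t_k\in C_c^\infty(R_k^{\delta/4})$. With $\Phi(z):=\phi(z_1)\phi(z_2)$ we have
\begin{equation}\label{e:div}
\pa_1t_1+\pa_2t_2=\phi(z_1)\phi(z_2)-\phi_*(z_1)\phi_*(z_2)=\Phi-\sum_{j=1}^4\Phi\circ S_j^{-1}.
\end{equation}
For $k\in\{1,2\}$ let $k':=3-k$. We choose:
\begin{itemize}
\item $l_k\in C_c^\infty(R_k^{\delta/2})$ with $l_k=z_{k'}$ on $R_k^{\delta/4}$;
\item $b_k\in C_c^\infty(R_k^{3\delta/4})$ with $b_k=z_k$ on $R_k^{\delta/2}$ and $\pa_kb_k\le1$ everywhere (the product of a function of $z_k$ with derivative at most $1$ and a cutoff in $z_{k'}$);
\item $h(z,c):=\chi(z)\,(z^2/2,\,cz)\in\mathbb C^2$ for $c\in\R$, where $\chi\in C_c^\infty(O^\delta)$ equals $1$ on $O^{3\delta/4}$.
\end{itemize}
Set $Y(z,c):=(t_1,l_1,b_1,t_2,l_2,b_2,h)\in\R^{10}$, and define $u=(u^0,u^1):\R^2\to\R^{20}$ by
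\[
u^i(x):=\sum_{|w|\equiv i\ (\mathrm{mod}\ 2)}\rho^{|w|}\,Y(S_w^{-1}x,c_w).
\]
By \eqref{e:overlap}, the terms of each sum have disjoint supports. Their gradients are uniformly bounded, so $u$ is Lipschitz. Outside $\mathsf C$ the sums are locally finite and $u$ is smooth.

The numbers $c_w$ let us recover all of $Du$ from a single term. Let $\chi_j$ be a smooth function equal to $1$ on $[j,j+\frac12]$ and supported in $(j-\frac14,j+\frac34)$. If $x=S_wz$ with $z\in O^\delta$, $|w|\equiv i$ and $c=c_w$, then \eqref{e:overlap} gives
\begin{align*}
Du^i(x)&=D_zY(z,c),\\
Du^{1-i}(x)&=\sum_{j=1}^4\Big[(D_zY)\big(S_j^{-1}z,\,j+\tfrac c{10}\big)+\chi_j(c)\,(D_zY)\big(S_jz,\,10(c-j)\big)\Big].
\end{align*}
So $Du(x)=\Xi^i(z,c)$, where the smooth maps $\Xi^0,\Xi^1:\mathbb C\times\R\to\R^{20\times2}$ do not depend on $w$.

\subsection{Rigidity of the set of gradients}
Let $\G$ be the closure of $Du(Q\setminus\mathsf C)$. For a matrix $A\in\R^{20\times2}$, denote by $\mathbf t^i_k,\mathbf l^i_k,\mathbf b^i_k\in\R^2$ and $\mathbf h^i\in\R^{4\times2}$ the rows and the block that correspond to the components $t_k,l_k,b_k,h$ of $u^i$. Let $[z,c]$ be the real matrix of the map $\xi\mapsto(z\xi,c\xi)$ from $\mathbb C$ to $\mathbb C^2$. Every $A\in\G$ satisfies:
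\begin{itemize}
\item[(G1)] $\sum_{i,k}\mathbf t^i_k\cdot e_k=1$;
\item[(G2)] if $\mathbf t^i_k\ne0$, then $\mathbf l^i_k=e_{k'}$;
\item[(G3)] if $\mathbf l^i_k\ne0$, then $\mathbf b^i_k=e_k$;
\item[(G4)] $\mathbf b^i_k\cdot e_k\le1$;
\item[(G5)] if $\mathbf b^i_k\ne0$, then $\mathbf h^i=[z,c]$ and $A=\Xi^i(z,c)$ for some $(z,c)\in\mathbb C\times\R$.
\end{itemize}
These conditions are closed, so it suffices to check them for $A=Du(x)$ with $x\in Q\setminus\mathsf C$. By \eqref{e:div}, the sum in (G1) telescopes to $\Phi(x)=1$. The others follow from the nesting of the supports.

For a $4\times2$ matrix $\mathbf h$, let $\Delta(\mathbf h)$ be the sum of the determinants of its upper and lower $2\times2$ blocks. Note that $\Delta([z,c])=|z|^2+c^2$.

\begin{lemma}\label{l:rigid}
The set $\G$ has the following properties.
\begin{itemize}
\item[(i)] Let $\nu$ be a probability measure on $\G$ with barycenter $\bar A$. If the mean of every $2\times2$ minor equals its value at $\bar A$, then $\nu$ is a Dirac mass.
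\item[(ii)] Every point of $\G$ has a neighborhood $\mathcal N$ for which there are a linear combination $q$ of $2\times2$ minors and a smooth function $g\ge0$ such that, for all $A\in\G\cap\mathcal N$, we have $g(A)=0$ and
\[
D^2g(A)[X,X]+2q(X)>0\quad\forall X\ne0,\qquad q(A'-A)>0\quad\forall A'\in\G\setminus\{A\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) By (G1) there are $i,k$ with $\bar{\mathbf t}^i_k\cdot e_k\ne0$. We drop these indices. By (G2) and (G3), on $\G$ we have
\[
\mathbf t\wedge(\mathbf l-e_{k'})=0,\qquad(\mathbf b-e_k)\wedge\mathbf t=0,\qquad(\mathbf b-e_k)\wedge\mathbf l=0 .
\]
The left sides are linear combinations of entries and minors, so they also vanish at $\bar A$. The first identity gives $\bar{\mathbf t}\wedge\bar{\mathbf l}=\bar{\mathbf t}\wedge e_{k'}\ne0$. The other two then force $\bar{\mathbf b}=e_k$. By (G4), $\mathbf b\cdot e_k=1$ holds $\nu$-a.e., so (G5) applies $\nu$-a.e. The hypothesis for $\Delta(\mathbf h)$ now reads
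\[
\int(|z|^2+c^2)\,d\nu=\Big|\int z\,d\nu\Big|^2+\Big(\int c\,d\nu\Big)^2 .
\]
Hence $(z,c)$ is $\nu$-a.e.\ constant, and so is $A=\Xi^i(z,c)$.

(ii) By (G1), the open sets $\mathcal N=\{\mathbf t^i_k\ne0\}$ cover $\G$. Fix one and drop the indices. On $\G\cap\mathcal N$ we have $\mathbf l=e_{k'}$, $\mathbf b=e_k$, $\mathbf h=[z,c]$ and $A=\Xi^i(z,c)$. Set
\[
q(X):=\Delta(\mathbf h(X))+\Lambda_1\,\frac{\mathbf b(X)\wedge\mathbf l(X)}{e_k\wedge e_{k'}} .
\]
For $A\in\G\cap\mathcal N$ and $A'\in\G$, the identity $(\mathbf b'-e_k)\wedge\mathbf l'=0$ gives
\[
q(A'-A)=\Delta(\mathbf h'-\mathbf h)+\Lambda_1(1-\mathbf b'\cdot e_k).
\]
If $\mathbf b'=0$, this is positive once $\Lambda_1$ is large, since $\G$ is bounded. If $\mathbf b'\ne0$, then by (G4) and (G5) it is at least $|z'-z|^2+(c'-c)^2$, which is positive unless $A'=A$.

Let $\zeta(X)\in\mathbb C\times\R$ be such that $[\zeta(X)]$ is the orthogonal projection of $\mathbf h(X)$ on the space of matrices $[z,c]$. The function
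\[
g_0(X):=|X-\Xi^i(\zeta(X))|^2+|\mathbf h(X)-[\zeta(X)]|^2+|\mathbf b(X)-e_k|^2
\]
vanishes on the closure of $\G\cap\mathcal N$. Suppose $D^2g_0(A)[X,X]=0$ at a point $A$ of this closure. Then $X=D\Xi^i(\zeta(A))\zeta(X)$, $\mathbf h(X)=[\zeta(X)]$ and $\mathbf b(X)=0$. So $q(X)=|\zeta(X)|^2$, which is positive unless $X=0$. By compactness, a large multiple $g$ of $g_0$ has the required property.
\end{proof}

From now on we regard $u$ as a map $\R^d\to\R^{N-d}$ which depends only on $(x_1,x_2)$ and whose additional components vanish. Lemma~\ref{l:rigid} remains true with the same proof, after padding $\G$ and $\Xi^i$ with zeros. For $A\in\R^{(N-d)\times d}$, let $M(A)$ be the vector of all minors of order at least $2$, and let $\MM(A):=(A,M(A))$. Properties (i) and (ii) are preserved when $u$ is multiplied by a positive constant. So we may assume that $|\MM|\le1$ on $\G$.

\subsection{A convex function of the minors}

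\begin{lemma}\label{l:convex}
There is a smooth function $\Theta$, with $D^2\Theta\ge c\,\Id$ for some $c>0$, such that $W:=\Theta\circ\MM$ is nonnegative and vanishes on $\G$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Glue the data of Lemma~\ref{l:rigid}(ii) with a partition of unity. The two inequalities there are preserved by convex combinations, and the local functions $g$ vanish to second order on $\G$ in their neighborhoods. We obtain a smooth $g\ge0$ vanishing on $\G$, and a smooth family $q_A=\mathbf q(A)\cdot M$ of combinations of $2\times2$ minors, such that both inequalities hold at every $A\in\G$ with $q=q_A$. For $\xi=(A,P)$ put $\mathcal R(\xi):=P-M(A)$ and
\[
\Theta_0(\xi):=g(A)-\mathbf q(A)\cdot\mathcal R(\xi)+\Lambda_2|\mathcal R(\xi)|^2 .
\]
Then $\Theta_0\circ\MM=g$. Let $Z:=\MM(\G)$. For distinct points $\xi=\MM(A)$ and $\xi'=\MM(A')$ of $Z$,
\[
\Theta_0(\xi')-\Theta_0(\xi)-D\Theta_0(\xi)(\xi'-\xi)=q_A(A'-A)>0 .
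\]
The second derivative of $\Theta_0$ at $\xi$ in the direction $(X,\dot P)$ is
\[
D^2g(A)[X,X]+2q_A(X)-2(D\mathbf q(A)X)\cdot\dot{\mathcal R}+2\Lambda_2|\dot{\mathcal R}|^2,\qquad\dot{\mathcal R}:=\dot P-DM(A)X .
\]
For large $\Lambda_2$ this is positive definite at all points of $Z$.

\medskip
\emph{Step 2.} We use a standard convex extension, cf.\ \cite{SY,MS}. By Step 1 and compactness, there are $c>0$ and a compact neighborhood $Z'$ of $Z$ such that $\Theta_0-c|\xi|^2$ has positive definite Hessian on $Z'$ and lies, on $Z'$, above its tangent planes at all points of $Z'$. The supremum $\Psi$ of these affine functions is convex and equals $\Theta_0-c|\xi|^2$ on $Z'$. Let $\chi$ be a cutoff supported in the interior of $Z'$ and equal to $1$ near $Z$, and let $\Psi_\epsilon$ be a mollification of $\Psi$. The function $\chi\Psi+(1-\chi)\Psi_\epsilon$ is smooth. It is convex for small $\epsilon$, because $\Psi_\epsilon\to\Psi$ in $C^2$ near $\spt\chi$. Adding $c|\xi|^2$, we get a smooth uniformly convex function $\Theta_1$ equal to $\Theta_0$ near $Z$.

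\medskip
\emph{Step 3.} The function $\Theta_1\circ\MM$ is nonnegative near $\G$ and near infinity. So the closure $\mathcal B$ of $\{\Theta_1\circ\MM<0\}$ is compact and disjoint from $\G$. By Lemma~\ref{l:rigid}(i), $\MM(\mathcal B)$ is disjoint from the convex hull $Z^{\rm co}$ of $Z$. Mollifying $(\dist(\cdot,Z^{\rm co})-\epsilon)_+$ for small $\epsilon$, we find a smooth convex function $\Theta_2\ge0$ which vanishes on $Z$ and is positive on $\MM(\mathcal B)$. Take $\Theta:=\Theta_1+\Lambda_3\Theta_2$ with $\Lambda_3$ large.
\end{proof}

\subsection{The Lagrangian}
Write $\xi\in\Lambda_d\R^N$ as $(\xi_0,\xi')$, in orthonormal coordinates in which the graph of $A$ is spanned by $(1,\MM(A))$. Since test sets need not be orientable, we do not deduce \eqref{e:ell} from convexity. We use the classical argument by projections.

For $L\in\R^{d\times(N-d)}$, let $\alpha_L$ be the pull-back of the volume form of $\R^d$ under $\pi_L(x,z):=x+Lz$. By the Cauchy--Binet formula, $\alpha_L(\xi)=\xi_0+\MM(L^T)\cdot\xi'$. For every test pair,
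\begin{equation}\label{e:proj}
\int_S|\alpha_L(\tau_S)|\,d\H^d\ge\int_D|\alpha_L(\tau_D)|\,d\H^d,\qquad\H^d(S)\ge\H^d(D).
\end{equation}
Indeed, if $\pi_L$ is injective on $D$, then $\pi_L(S)\supset\pi_L(D)$, since otherwise a radial projection would produce a retraction onto $\pa D$. The area formula gives the first inequality. The second follows in the same way from the orthogonal projection on the plane of $D$.

Let $\mathcal L$ be a ball centered at $L=0$ on which $|\MM(L^T)|\le\frac1{20}$. The convex hull of $\{\MM(L^T):L\in\mathcal L\}$ is a neighborhood of $0$. Otherwise there is $\xi'\ne0$ with $\MM(L^T)\cdot\xi'\ge0$ on $\mathcal L$. This polynomial is affine in each entry, hence harmonic, and it vanishes at $0$. So it vanishes identically, against the linear independence of the minors. Consequently every linear form close enough to $\alpha_0$ can be written as a finite sum
\begin{equation}\label{e:sum}
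\sum_lm_l\,\alpha_{L_l},\qquad L_l\in\mathcal L,\quad m_l\ge0,\quad\sum_lm_l\le\tfrac{11}{10}.
\end{equation}

\begin{lemma}\label{l:F}
There is a norm $F$ with the smoothness, convexity and ellipticity stated in Theorem~\ref{t:example} such that $F(\xi)\ge|\xi_0|$ for all simple $\xi$, with equality for $\xi=(1,\MM(A))$, $A\in\G$.
\end{lemma}

\begin{proof}
On the cone $\mathcal K:=\{\xi\ne0:|\xi'|\le4|\xi_0|\}$ define
\[
F_1(\xi):=|\xi_0|\big(1+\eta\,\Theta(\xi'/\xi_0)\big).
\]
Choose first $\eta>0$ and then $\gamma\in(0,\frac1{20})$ so small that the following hold. We have $|\eta\Theta(\xi')|\le\frac1{10}$ for $|\xi'|\le4$. The function $F_1-\gamma|\cdot|$ is convex on $\mathcal K^+:=\mathcal K\cap\{\xi_0>0\}$. At each $\xi\in\mathcal K^+$ its differential has a representation \eqref{e:sum}. Let $Z_\xi:=\sum_lm_l|\alpha_{L_l}|$ be the corresponding seminorm, and put
\[
\widetilde F_1:=\gamma|\cdot|+\sup_{\xi\in\mathcal K^+}Z_\xi .
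\]
On $\mathcal K^+$ we have $\xi_0\ge|\xi|/\sqrt{17}$, so the forms $\alpha_L$, $L\in\mathcal L$, are positive there. Hence $\widetilde F_1=F_1$ on $\mathcal K$, and at $\pm\xi$ with $\xi\in\mathcal K^+$ the supremum is attained by $Z_\xi$. Outside $\mathcal K$ we have $|\alpha_L|\le\frac3{10}|\cdot|$, and so $\widetilde F_1\le\frac25|\cdot|$.

Let $\varsigma$ be smooth and convex, with $\varsigma(r)\ge|r|$ and equality for $|r|\ge\frac1{21}$. For $x,y>0$ set $\Max(x,y):=\frac{x+y}2\big(1+\varsigma(\frac{x-y}{x+y})\big)$. This function is smooth, convex, $1$-homogeneous and nondecreasing in each variable. It is at least $\max\{x,y\}$, with equality when one argument is at least $\frac{11}{10}$ times the other. Define
\[
F:=\Max\big(\widetilde F_1,\tfrac12|\cdot|\big).
\]
The bounds above give $F=F_1$ for $|\xi'|\le|\xi_0|$ and $F=\frac12|\cdot|$ for $|\xi'|\ge3|\xi_0|$. Thus $F$ is even and smooth away from $0$. For simple $\xi\in\mathcal K$, Lemma~\ref{l:convex} gives $F(\xi)\ge F_1(\xi)\ge|\xi_0|$, with equality when the slope lies in $\G$. Outside $\mathcal K$ we have $F(\xi)=\frac12|\xi|\ge|\xi_0|$.

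Fix $\xi\ne0$, and let $(\beta_1,\beta_2)$ be the gradient of $\Max$ at $(\widetilde F_1(\xi),\frac12|\xi|)$. Then $\beta_1,\beta_2\ge0$, $\beta_1+\beta_2\ge1$, and $F\ge\beta_1\widetilde F_1+\frac12\beta_2|\cdot|$ with equality at $\xi$. Moreover $\beta_1=0$ unless $\xi\in\mathcal K$. Hence $F-\gamma|\cdot|$ is touched from below at $\xi$ by a combination, with nonnegative coefficients, of $|\cdot|$ and of functions $|\alpha_L|$. Such combinations are convex, so $F-\gamma|\cdot|$ is convex. Taking $\xi=\tau_D$ and using \eqref{e:proj}, we obtain \eqref{e:ell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
Let $\Omega_2$ be a smooth convex domain with $\mathsf C\subset\Omega_2\subset Q$, and let $\Omega:=\Omega_2\times(-1,1)^{d-2}$. For $d=2$ the curve $H$ is smooth. Since $Du\in\G$ a.e.\ in $\Omega$, Lemma~\ref{l:F} gives $\FF(K)=|\Omega|$.

\medskip
\noindent(a): Let $\P$ consist of the bounded, relatively closed, rectifiable sets $S\subset H^c$ for which $H$ is not a retract of $S\cup H$. It contains $K$. A deformation $\vphi$ of $S$ as in the definition of a Lipschitz class extends continuously by the identity on $H$. A retraction of $\vphi(S)\cup H$ onto $H$ would then give one of $S\cup H$. So $\P$ is a Lipschitz class. If $S\in\P$, then $\pi(S)\supset\Omega$, again by radial projection. Therefore
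\[
\FF(S)\ge\int_S|\alpha_0(\tau_S)|\,d\H^d\ge|\Omega|=\FF(K).
\]

\noindent(b): By the constancy theorem, $\pi$ pushes every competing current forward to the current of integration over $\Omega$. The same inequality applies.

\medskip
\noindent(c): The map $u$ is smooth outside $\mathsf C\times\R^{d-2}$. Every neighborhood of a point of $\mathsf C$ contains a square $S_w(Q)$ with $|w|$ even. At the points $S_w(0)$ and $S_w(1)$, the block $\mathbf h^0$ of $Du$ takes the values $[0,c_w]$ and $[1,c_w]$, up to the fixed normalizing factor. So $u$ is not $C^1$ near any point of $\mathsf C\times\R^{d-2}$. A Lipschitz graph which is a $C^1$ submanifold is the graph of a $C^1$ map. Hence $\Sing(K)$ is the graph of $u$ over $\mathsf C\times(-1,1)^{d-2}$, and its dimension is $s$.
\end{proof}

\end{document}
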